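\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb R}
\newcommand\del{\partial}
\newcommand\eps{\epsilon}
\newcommand\cA{\mathcal A}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cP{\mathcal P}
\newcommand\cR{\mathcal R}
\newcommand\cU{\mathcal U}
\newcommand\cZ{\mathcal Z}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Vanishing viscosity limits for large wave fans]{Vanishing viscosity limits for large wave fans. Viscous profiles without stability}
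\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A solution of the Riemann problem is customarily accepted when each of its shocks has a viscous profile. That the whole solution is then a limit of viscous solutions has been known for weak waves, for special systems, or under a spectral stability condition on the profiles. We prove it, with suitably prepared initial data, for analytic parabolic systems and for a class of hyperbolic-parabolic systems containing the Navier--Stokes--Fourier equations. The solution may contain any number of rarefactions, contact discontinuities and nondegenerate noncharacteristic shocks, of any amplitude. The shocks may be undercompressive or overcompressive, and their profiles may be unstable. We conclude with applications to gas dynamics and to solutions with infinitely many shocks.
\end{abstract}
\maketitle

\section{Introduction}

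\subsection{Background and notation}

We consider a system of conservation laws and its viscous regularization,
\begin{align}
\del_tu+\del_xf(u)&=0,\label{eq:inv}\\
\cE(u):=\del_tu+\del_xf(u)-\eps\,\del_x\big(B(u)\del_xu\big)&=0,\label{eq:visc}
\end{align}
where $u$ takes values in an open set $\cU\subset\RR^n$. We write $A=Df$. Since the work of Gelfand \cite{Gel}, Riemann problems for \eqref{eq:inv} have been solved by juxtaposing centered waves and those shocks which are limits of traveling waves of \eqref{eq:visc}. This rule examines one shock at a time. Its purpose is to produce limits of solutions of \eqref{eq:visc}, and we ask whether it does: \emph{is a Riemann solution whose shocks have viscous profiles a vanishing viscosity limit?}

For weak waves and artificial viscosity, the answer follows from the theory of Bianchini and Bressan \cite{BB}, which was preceded by the matched expansions of Goodman and Xin \cite{GX} and Yu \cite{Yu}. For weak waves in a heat-conducting gas we refer to Huang, Wang and Yang \cite{HWY} and Kang, Vasseur and Wang \cite{KVW}. Strong shocks were treated by Rousset \cite{Rou} and by Gu\`es, M\'etivier, Williams and Zumbrun \cite{GMWZ1,GMWZ2}, who allow physical viscosity and nonclassical shocks. These authors assume an Evans function condition, which requires the profiles to be spectrally stable. Barotropic shocks of arbitrary strength are treated in the recent preprint \cite{Baro}. For general systems, however, the stability of a strong shock has to be checked case by case, often numerically \cite{HLZ}. It may fail, even for a gas with a convex entropy \cite{BFZ}.

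More is known when $\eps$ is replaced by $\eps t$, as proposed by Dafermos \cite{Daf}, since the problem becomes an ordinary differential equation. Schecter \cite{Sch} and Schecter and Szmolyan \cite{SS} obtained large Riemann solutions as limits of this regularization under transversality conditions alone. For the true viscosity, Plohr, Schecter and Marchesin \cite[Section~9]{PSM} recently pointed out that profiles for the individual shocks do not guarantee that a solution with several shocks is a viscous limit. They left this question open for their solutions with infinitely many undercompressive shocks.

We show that the stability of the profiles is not needed. We work with the following systems.

\begin{assumption}\label{as:sys}
The maps $f,B$ are real analytic. There are an integer $0\le r<n$ and an analytic change of unknown $u=(v,E(q))$, with $q=(v,\omega)\in\RR^r\times\RR^{n-r}$, such that
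\[
f(u)=\big(M\omega,\,G(q)\big),\qquad B(u)\del_xu=\big(0,\,b(q)\del_x\omega\big).
\]
Here $M$ is a constant matrix, and the eigenvalues of $a:=E_\omega^{-1}b$ have positive real parts.
\end{assumption}

The case $r=0$ is that of an arbitrary analytic parabolic system. The case $r=1$ includes the Navier--Stokes--Fourier equations in Lagrangian coordinates. Superscripts $I$ and $II$ denote the first $r$ and the last $n-r$ components of a vector.

We call a state $u\in\cU$ \emph{dissipative} if
\begin{equation}\label{eq:diss}
\text{the eigenvalues of } i\xi A(u)+\xi^2B(u)\text{ have nonnegative real parts for all }\xi\in\RR
\end{equation}
and if, when $r>0$, the symmetric part of $Mb^{-1}G_v$ is positive definite at $u$. Condition \eqref{eq:diss} is a weak form of the condition of Majda and Pego \cite{MP}.

\begin{definition}[Elementary waves]\label{def:waves}
A \emph{simple wave} from $u_-$ to $u_+$ is an analytic curve $\Gamma:[0,1]\to\cU$ joining these states, with $\Gamma'\ne0$ and $A(\Gamma)\Gamma'=\lambda\Gamma'$, where the speed $\lambda$ is nondecreasing. Along $\Gamma$, the eigenvalues of $A$ must be real, semisimple and of constant multiplicity. The wave is a contact discontinuity if $\lambda$ is constant, and a rarefaction otherwise.

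A \emph{shock} from $u_-$ to $u_+$ consists of a speed $s$, nonzero if $r>0$, and a profile $\phi$ satisfying
\begin{equation}\label{eq:profile}
B(\phi)\phi'=f(\phi)-f(u_-)-s(\phi-u_-),\qquad \phi(\pm\infty)=u_\pm .
\end{equation}
After $v$ is eliminated by the first $r$ equations, \eqref{eq:profile} is an ordinary differential equation for $\omega$. We require that $u_\pm$ be hyperbolic rest points of this equation.
\end{definition}

In particular, $A(u_\pm)-s$ is invertible. The linearization of \eqref{eq:profile} is
\[
\cL\alpha=(A(\phi)-s)\alpha-(DB(\phi)\alpha)\phi'-B(\phi)\alpha'.
\]
Let $V\subset\RR^{n-r}$ be the sum of the tangent spaces at $\phi(0)$ to the unstable manifold of $u_-$ and the stable manifold of $u_+$. The shock is \emph{nondegenerate} if either $V=\RR^{n-r}$, or $V$ is a hyperplane and $\cL\alpha=\phi-u_-$ has no bounded solution. The first alternative describes transversal Lax and overcompressive profiles. The second is the usual Melnikov condition for an undercompressive profile: the connection breaks at first order when $s$ varies (compare \cite{SMP}).

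A \emph{wave fan} is a finite sequence of states $u_0,\dots,u_p$ joined by elementary waves, such that the speeds of each wave are less than or equal to those of the next. It defines a weak solution $U(x/t)$ of \eqref{eq:inv} with Riemann data $(u_0,u_p)$. The \emph{states of the fan} are the $u_k$ and the points of its simple waves. The interior points of the shock profiles are not counted among them.

\subsection{Main result and outline of the paper}

A \emph{strong solution} of \eqref{eq:visc} is a continuous solution with $\del_tu,\del_xu,\del_x^2\omega\in L^2_{\rm loc}$.

\begin{theorem}\label{thm:main}
Under Assumption~\ref{as:sys}, let $U$ be a wave fan whose states are dissipative. Suppose that one of the following holds:
\begin{enumerate}
\item[(i)] all its waves are shocks;
\item[(ii)] all its shocks are nondegenerate, and each $A(u_k)$ is diagonalizable over $\RR$.
\end{enumerate}
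Then, for small $\eps$, there are times $T_\eps\to\infty$ and strong solutions $u^\eps$ of \eqref{eq:visc} on $[0,T_\eps]\times\RR$, with values in a fixed compact subset of $\cU$, such that
\[
\lim_{\eps\to0}\ \sup_{0<t\le T_\eps}\|u^\eps(t,\cdot)-U(\cdot/t)\|_{L^2(\RR)}=0.
\]
The convergence is uniform on compact subsets of $\{t>0\}$ which meet no shock and no contact discontinuity.
\end{theorem}

There is no restriction on the amplitudes, no Evans function condition and no Lopatinski condition. As in \cite{GX,Rou,GMWZ1}, the initial data of $u^\eps$ are part of the construction. They converge to the Riemann data in $L^2$. Some freedom in the data is natural here, because a Riemann problem may have several solutions with viscous profiles \cite{AMPZ}. The theorem applies to every one of them that meets its hypotheses.

The proof compares two quantities. In Sections~\ref{sec:outer} to~\ref{sec:match} we construct, for every $\kappa<1$, an approximate solution with an error of order $\exp(-\eps^{-\kappa}/C)$. The construction proceeds from left to right across the fan, so that no reflection problem has to be solved at a shock. In Section~\ref{sec:lin} we show that the linearized system, \emph{with no initial condition imposed}, has a right inverse of norm at most $\exp(C\eps^{-\kappa_0})$, for some $\kappa_0<1$. The choice $\kappa>\kappa_0$ gives an exact solution. Applications are given in Section~\ref{sec:appl}.

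Several ingredients have well-known antecedents. The matching of inner and outer solutions at a shock goes back to \cite{GX}, and the exchange of the roles of $t$ and $x$ is familiar in boundary control \cite{LR}. Stopping a divergent iteration at an exponentially small remainder is Neishtadt's method \cite{Nei}. Such remainders have been used against exponential growth in semiclassical analysis \cite{Ger}. Unstable modes are removed by a choice of data in the conditional stability theory of a single shock \cite{Zum} and in the construction of multi-solitons \cite{CMM}.

\section{Analysis of the outer region}\label{sec:outer}

\subsection{The approximate solution}

In Sections~\ref{sec:outer} to~\ref{sec:match} we fix $\delta,\kappa\in(0,1)$, $T\ge1$, and $\theta>1$ such that
\begin{equation}\label{eq:theta}
\kappa(2\theta-1)<1.
\end{equation}
Constants may depend on these numbers and on the fan. They never depend on $\eps$ or on the number of derivatives taken.

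A function is \emph{Gevrey} if $|\del^\beta F|\le C^{1+|\beta|}|\beta|!^\theta$ for all $\beta$. This class contains cutoff functions. On compact sets it is stable under products, composition, inversion of diffeomorphisms and the solution of differential equations \cite{Kom}.

\begin{definition}
A family of smooth functions $w=w^\eps$ is \emph{tame} if
\[
|\del^\beta w|\le\eps\,C^{1+|\beta|}|\beta|!^\theta\qquad\text{for }|\beta|\le\eps^{-\kappa}/C.
\]
A quantity is \emph{negligible} if it is bounded by $C\exp(-\eps^{-\kappa}/C)$. A family of smooth functions $u$ is an \emph{approximate solution} if $\cE(u)$ and $\del_x\cE(u)$ are negligible.
\end{definition}

In case (ii) we add two fictitious shocks, numbered $0$ and $p+1$. They have the constant profiles $u_0$ and $u_p$, and large speeds $-\bar s$ and $\bar s$. For large $|s|$, the linearized profile equation at a constant state has the matrix $-sa^{-1}+O(1)$, which is hyperbolic. Hence these shocks satisfy Definition~\ref{def:waves}, with $V=\RR^{n-r}$.

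Next we separate the waves and smooth the simple ones. Let $\psi$ be a nondecreasing Gevrey function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $x_k=2k\delta$. If the $k$th wave is a shock, we place it on the line $x=x_k+s_kt$. If it is a simple wave, we replace it by $\Gamma(\varsigma(t,x))$, where
\[
\del_t\varsigma+\lambda(\varsigma)\del_x\varsigma=0,\qquad\varsigma(0,x)=\psi\big((x-x_k)/\delta\big).
\]
These characteristics do not cross for $t\ge0$, and the waves do not meet. Call $u^\delta$ the resulting solution of \eqref{eq:inv}. Each part of each wave has been displaced by at most $(2p+1)\delta$. Therefore
\begin{equation}\label{eq:delta}
\sup_{t>0}\|u^\delta(t,\cdot)-U(\cdot/t)\|_{L^2}\le C_U\,\delta^{1/2},
\end{equation}
where $C_U$ depends on the fan only. For the same reason, $u^\delta\to U$ uniformly on the compact sets described in Theorem~\ref{thm:main}.

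Set $I=[0,T]$, $I'=[-t_0,T+1]$ and $d=\delta/16$. We take $t_0>0$ so small that, for $t\in I'$, the functions $\varsigma$ are Gevrey and distinct waves are at least $8d$ apart.

\begin{theorem}\label{thm:app}
For small $\eps$ there is an approximate solution $\tilde u$ on $I\times\RR$, equal to $u_0$ for $x\le-C$ and to $u_p$ for $x\ge C$, with the following property. There are shifts $\sigma_k(t)$, with $|\sigma_k|+|\sigma_k'|\le C\eps$, such that for $0\le l\le2$
\begin{equation}\label{eq:close}
\begin{aligned}
\Big|(\eps\del_x)^l\Big(\tilde u-\phi_k\Big(\frac{x-x_k-s_kt-\sigma_k(t)}\eps\Big)\Big)\Big|&\le C\eps
&&\text{if }|x-x_k-s_kt|\le d\text{ for a shock }k,\\
|(\eps\del_x)^l(\tilde u-u^\delta)|&\le C\eps&&\text{elsewhere.}
\end{aligned}
\end{equation}
\end{theorem}

In case (i) it suffices to join each profile to its end states by a cutoff, at a distance between $d$ and $2d$ from the shock. The error is then $O(e^{-1/(C\eps)})$. Until the end of Section~\ref{sec:match} we therefore assume (ii). Viscosity then perturbs the simple waves at order $\eps$, and this perturbation must be carried through the shocks.

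Fix a shock $x=x_*+st$, possibly fictitious, with profile $\phi$ and end states $u_\pm$. Let $\bar u$ be the Gevrey solution of \eqref{eq:inv} on $I'\times\RR$ which consists of the simple waves between this shock and the next one, extended by constants. Write $y_*=x-x_*-st$.

\begin{proposition}[Crossing a shock]\label{prop:cross}
Let $w^-$ be tame on $\{t\in I',\ |y_*|\le4d\}$, and suppose that $u_-+w^-$ is an approximate solution there for $t\in I$. Let $y_1>4d$. Then there is an approximate solution on $\{t\in I,\ -4d\le y_*\le y_1\}$ such that:
\begin{itemize}
\item it equals $u_-+w^-$ for $y_*\le-3d$;
\item it satisfies \eqref{eq:close} for $|y_*|\le3d$, with a shift as in Theorem~\ref{thm:app};
\item it equals $\bar u+w^+$ for $y_*\ge3d$, where $w^+$ is tame on $\{t\in I',\ 3d\le y_*\le y_1\}$.
\end{itemize}
For the shock $p+1$ one has $w^+=0$ for $t\in I$ and $y_*\ge C$, with $C$ independent of $y_1$.
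\end{proposition}

The proof is completed in Section~\ref{sec:match}.

\subsection{The outer equation as an evolution in space}

Choose a Gevrey function $c(t,x)$ which equals $s$ for $y_*\le4d$ and is nowhere an eigenvalue of $A(\bar u)$. If $s$ is a convex combination of two consecutive distinct eigenvalues of $A(u_+)$, take the same combination of the eigenvalues of $A(\bar u)$. Otherwise, keep a constant distance from the extreme eigenvalue. This is possible because the multiplicities are constant along simple waves.

Define $X(t,y)$ by $\del_tX=c(t,X)$ and $X(0,y)=x_*+y$. Then $X=x_*+st+y$ for $y\le4d$. Take $L$ such that $X(t,L)\ge x_*+st+y_1+1$ on $I'$. To the right of the shock we seek a solution of the form
\begin{equation}\label{eq:outans}
u\big(t,X(t,y)+\sigma(t)\big)=\bar u\big(t,X(t,y)\big)+w(t,y),\qquad \sigma(t)=\int_0^t\tau(t')\,dt',
\end{equation}
for $0\le y\le L$. The unknowns are $w$ and the correction $\tau$ of the shock speed. In the variables $(t,x')$, with $x'=x-\sigma(t)$, we have
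\begin{multline*}
\cE(u)=\del_tw+\del_{x'}(A(\bar u)w)-\tau\del_{x'}(\bar u+w)
+\del_{x'}\big(f(\bar u+w)-f(\bar u)-A(\bar u)w\big)\\
-\eps\del_{x'}\big(B(\bar u+w)\del_{x'}(\bar u+w)\big).
\end{multline*}
Passing to $(t,y)$ and setting $\mathsf C=\del_yX\,(A(\bar u)-c)^{-1}$, we get
\begin{equation}\label{eq:outer}
\mathsf C\,\cE(u)=Hw-\tau\mathsf e-\cN(w,\tau),\qquad H=\del_y+\mathsf C\del_t+\mathsf D .
\end{equation}
Here $\mathsf D$ and $\mathsf e$ are Gevrey and vanish near $y=0$, and
\[
\cN=\eps\,\cN_1(t,y;w,\del_yw,\del_y^2w)+\cN_2(t,y;w,\del_yw,\tau).
\]
The $\cN_i$ are power series in their last three arguments, and $\cN_2$ starts with quadratic terms. By Cauchy's estimates, the derivatives of order $\beta$ of the coefficients of degree $k$ are bounded by $C^{1+k+|\beta|}|\beta|!^\theta$.

The matrix $\mathsf C$ has a real Gevrey basis of eigenvectors which is constant near $y=0$. To obtain it, choose an analytic basis along each curve $\Gamma$, and match these bases at the intermediate states. Finally, in all the coefficients we replace $t$ by a Gevrey function $\RR\to I'$ which equals $t$ on $I$ and is locally constant near infinity. The right-hand side of \eqref{eq:outer} is then defined on $\RR\times[0,L]$, and the identity holds for $t\in I$.

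Choose $\ell\in(0,1]$ such that the eigenvalues of $\ell(A(u_+)-s)^{-1}$ lie in $[-\frac12,\frac12]$. In the rest of this section, $\del^\beta=\del_t^{\beta_1}(\ell\del_y)^{\beta_2}$. For $K>0$ and $0<\rho\le1$, put
\[
m_i(w)=\max_{|\beta|=i}\sup e^{-Kiy}|\del^\beta w|,\qquad
|w|_j=\sum_{i=0}^j\frac{\rho^i}{i!^\theta}m_i(w),\qquad
\|w\|_j=\sum_{i=0}^j(1+i)\frac{\rho^i}{i!^\theta}m_i(w).
\]
We use the same notation for functions of $t$ alone. Both norms are submultiplicative, by Leibniz's rule. A shift of the summation index gives
\begin{equation}\label{eq:loss}
\|\del w\|_{j-1}\le Cj^\theta\|w\|_j,\qquad
|\del w|_{j-1}\le Cj^{\theta-1}\|w\|_j,\qquad
|\del^2w|_{j-2}\le Cj^{2\theta-1}\|w\|_j .
\end{equation}

\begin{lemma}\label{lem:transport}
There is $K$ such that, for small $\rho$ and all $j$, the solution of $Hw=h$, $w(t,0)=g(t)$ satisfies
\[
\|w\|_j\le C\big(|h|_j+\|g\|_j\big).
\]
\end{lemma}

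\begin{proof}
For small $\rho$, multiplication by a Gevrey function is bounded in both norms, uniformly in $j$ and $K$. We may thus assume that $\mathsf C$ is diagonal. Let $C_1\ge1$ be a Gevrey constant for $\mathsf C$ and $\mathsf D$, and set
\[
n_i=\max_{|\beta|=i}\sup e^{-K(i+1)y}|\del^\beta w|.
\]
These numbers are finite for $i\le j$, by the method of characteristics.

Near $y=0$ we have $\ell\del_yw=-\ell\mathsf C\del_tw+\ell h$, with $\mathsf C$ constant. Iterating this relation, we see that the derivatives of order $i$ at $y=0$ are bounded by $b_i=m_i(g)+2m_{i-1}(h)$, where $m_{-1}=0$. We apply $\del^\beta$ to the equation and integrate along characteristics. The weight contributes a factor $1/(K(i+1))$, so that
\[
(i+1)n_i\le(i+1)b_i+\frac1K\Big(m_i(h)+\sum_{k=1}^i\binom ikC_1^{1+k}k!^\theta n_{i-k+1}+\sum_{k=0}^i\binom ikC_1^{1+k}k!^\theta n_{i-k}\Big).
\]
For $1\le k\le i$ we have $k!\,(i-k+1)!\le i!$, and hence
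\[
\binom ik\Big(\frac{k!\,(i-k+1)!}{i!}\Big)^\theta\le i-k+1 .
\]
Multiply the previous inequality by $\rho^i/i!^\theta$ and sum over $i\le j$. If $C_1\rho\le\frac12$, the quantity $\Sigma=\sum_{i\le j}(i+1)\rho^in_i/i!^\theta$ satisfies
\[
\Sigma\le C(|h|_j+\|g\|_j)+\frac{2C_1^2+2C_1}K\,\Sigma .
\]
We take $K=8C_1^2$ and use $\|w\|_j\le e^{KL}\Sigma$.
\end{proof}

We now fix $K$. We also fix $\rho$, small in terms of the Gevrey constants of the coefficients, of the cutoffs below and of $w^-$. Let $J=\lfloor c_0\eps^{-\kappa}\rfloor$, with $c_0>0$ so small that the bounds on $w^-$ hold up to order $J+4$. By \eqref{eq:theta},
\[
\eta:=\eps J^{2\theta-1}\to0,\qquad\text{and}\qquad\eps\le\eps J^\theta\le\eta .
\]

\begin{lemma}\label{lem:N}
One has $|\cN(0,0)|_J\le C\eps$. Let $N>0$ be fixed and $\eps$ small. For $3\le j\le J$, on the ball $\|w\|_j+\|\tau\|_j\le N\eps$, the map $\cN$ is Lipschitz for the target norm $|\cdot|_{j-2}$, with constant $C_N\eta$.
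\end{lemma}

\begin{proof}
The series $\cN_1,\cN_2$ converge on a fixed ball for the algebra norm $|\cdot|_{j-2}$. By \eqref{eq:loss}, the arguments of $\cN_1$ have norm at most $CN\eta$, so $\eps\cN_1$ has Lipschitz constant $C\eps J^{2\theta-1}$. The arguments of $\cN_2$ have norm at most $CN\eps J^{\theta-1}$. As $\cN_2$ starts with quadratic terms, its Lipschitz constant is at most $CN\eps J^{2\theta-2}$. Finally, $\cN(0,0)$ is $\eps$ times a Gevrey function.
\end{proof}

\section{Analysis of the shock layer}\label{sec:layer}

Near the shock we use $y=y_*-\sigma(t)$ and the fast variable $z=y/\eps$. In the variables $(t,z)$,
\[
\eps\,\cE(u)=\eps\del_tu+\del_z\cF[u],\qquad\cF[u]=f(u)-(s+\tau)u-B(u)\del_zu .
\]
Let $\chi$ be a Gevrey cutoff equal to $1$ on $[-2d,2d]$ and supported in $[-3d,3d]$. Let $\chi_0$ be a Gevrey cutoff equal to $1$ near $I$ and supported in $I'$. The layer sees the outer corrections
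\[
W^-=\chi_0(t)\chi(\eps z)\,w^-\big(t,x_*+st+\sigma(t)+\eps z\big),\qquad W^+=\chi(\eps z)\,w(t,\eps z),
\]
the second being needed only for $z\ge0$. With a new unknown $\alpha(t,z)$, decaying as $|z|\to\infty$, we set
\[
u^{\rm in}=\phi(z)+(1-\psi(z))W^-+\psi(z)W^++\alpha,\qquad\cF^\pm=\cF[u_\pm+W^\pm].
\]
The \emph{matching defect} is
\[
\cM=\cF[u^{\rm in}]-(1-\psi)\cF^--\psi\cF^++\int_{-\infty}^z\big(\eps\del_t\alpha+\psi'(\cF^+-\cF^-)\big)\,dz'.
\]
Differentiating in $z$, we obtain the identity
\begin{equation}\label{eq:identity}
\cE(u^{\rm in})=(1-\psi)\,\cE(u_-+W^-)+\psi\,\cE(u_++W^+)+\eps^{-1}\del_z\cM .
\end{equation}
We shall see that, with $g=w(\cdot,0)$, the principal part of $\cM$ is
\[
\mathbb L(\alpha,g,\tau)=\cL(\alpha+\psi g)-\tau(\phi-u_-).
\]

Let $\nu>0$ be such that the eigenvalues of the profile equation at $u_\pm$ have real parts larger than $2\nu$ in absolute value. Then $\phi-u_\pm$ and its derivatives are $O(e^{-2\nu|z|})$ as $z\to\pm\infty$. For small $\eps$ we have $KJ\eps\le\nu/2$. For $j\le J$ and $z_+=\max(z,0)$, define
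\[
\|F\|_{\cA_j^k}=\sum_{i=0}^j(1+i)\frac{\rho^i}{i!^\theta}\sum_{l=0}^k\frac1{l!}\sup_{t,z}e^{-Ki\eps z_+}|\del_t^i\del_z^lF|.
\]
Define $\|F\|_{\cD_j^k}$ in the same way, with an extra factor $e^{\nu|z|}$ in the supremum. The first norm is submultiplicative, and $\|F_1F_2\|_{\cD^k_j}\le\|F_1\|_{\cA^k_j}\|F_2\|_{\cD^k_j}$. Let $\cZ_j$ be the space of functions $h=h_1(t,z)+\psi(z)h_\infty(t)$ with the norm
\[
\|h\|_{\cZ_j}=\|h_1^I\|_{\cD_j^3}+\|h_1^{II}\|_{\cD_j^2}+\|h_\infty\|_j .
\]
The operator $\int_{-\infty}^z$ is bounded from $\cD_j^2$ to $\cZ_j$. Also $\|\mathbb L(\alpha,g,\tau)\|_{\cZ_j}\le C(\|\alpha\|_{\cD^3_j}+\|g\|_j+\|\tau\|_j)$, because the first $r$ components of $\cL$ contain no derivative.

\begin{lemma}\label{lem:S}
The operator $\mathbb L$ has a linear right inverse $\mathbb S$, which acts at each fixed $t$ and does not depend on $t$, $j$ or $\eps$. The triple $(\alpha,g,\tau)=\mathbb Sh$ satisfies
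\[
\|\alpha\|_{\cD_j^3}+\|g\|_j+\|\tau\|_j\le C\|h\|_{\cZ_j}.
\]
\end{lemma}

For $\Xi=(w,\alpha,\tau)$, with $\tau$ supported in $I'$, we write
\[
\|\Xi\|_j=\|w\|_j+\|\alpha\|_{\cD_j^3}+\|\tau\|_j,\qquad
\cR(\Xi)=\mathbb L\big(\alpha,w(\cdot,0),\tau\big)-\cM .
\]

\begin{lemma}\label{lem:R}
One has $\|\cR(0)\|_{\cZ_J}\le C\eps$. Let $N>0$ be fixed and $\eps$ small. For $3\le j\le J$, the map $\cR$ is Lipschitz from the ball $\|\Xi\|_j\le N\eps$ into $\cZ_{j-3}$, with constant $C_N\eta$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:S}]
First let $h$ decay. With $(\hat v,\hat\omega)=Dq(\phi)\alpha$, the equation $\cL\alpha=h$ reads
\begin{equation}\label{eq:linode}
s\hat v=M\hat\omega-h^I,\qquad\hat\omega'=\mathsf A_0(z)\hat\omega+\mathsf A_1(z)h .
\end{equation}
The coefficients have bounded derivatives, and $\mathsf A_0(\pm\infty)$ are hyperbolic. The homogeneous equation thus has an exponential dichotomy on each half-line \cite{Cop}. We solve \eqref{eq:linode} on each half-line with a Green kernel bounded by $Ce^{-2\nu|z-z'|}$, and call $\Delta(h)$ the jump of $\hat\omega$ at $0$. If $\Delta(h)\in V$, we remove the jump by adding decaying homogeneous solutions on the two half-lines. They can be chosen linearly in $\Delta(h)$, and they are $O(|\Delta(h)|e^{-2\nu|z|})$.

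For general $h$ and any $\tau$, put
\[
g=(A(u_+)-s)^{-1}\big(h_\infty+\tau(u_+-u_-)\big),\qquad h_\tau=h+\tau(\phi-u_-)-\cL(\psi g).
\]
Then $h_\tau$ decays, and we must solve $\cL\alpha=h_\tau$. If $V=\RR^{n-r}$, we take $\tau=0$. Otherwise $\Delta(h_\tau)\in V$ is one affine equation for $\tau$. If its slope were zero, the choice $h=0$, $\tau=1$ would give a bounded solution $\alpha+\psi g$ of $\cL(\cdot)=\phi-u_-$, contrary to nondegeneracy. Hence this equation determines $\tau$ as a bounded linear function of $h$.

The construction commutes with $\del_t$. The weights $e^{\nu|z|-Ki\eps z_+}$ are at least $1$, and their logarithms are $\nu$-Lipschitz. So the kernels are bounded on the corresponding weighted $L^\infty$ spaces, uniformly in $i\le J$. The $z$-derivatives are estimated from \eqref{eq:linode}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:R}]
\emph{Step 1: the outer corrections.} Since $\del_z=\eps\del_y$, the inequalities \eqref{eq:loss} and their analogue for $\alpha$ give
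\begin{equation}\label{eq:Wplus}
\|W^+\|_{\cA^3_{j-3}}\le C\|w\|_j,\qquad
\|\del_zW^+\|_{\cA^2_{j-3}}\le C\eta\|w\|_j,\qquad
\|\eps\del_t\alpha\|_{\cD^3_{j-1}}\le C\eta\|\alpha\|_{\cD^3_j}.
\end{equation}
The norms of $W^+$ are taken over $z\ge0$.

To treat $W^-$, suppose that $|\del^\beta F|\le C_1^{1+|\beta|}|\beta|!^\theta$ for $|\beta|\le j$. We use Fa\`a di Bruno's formula and the inequality $k!\,l_1!\cdots l_k!\le(l_1+\dots+l_k)!$, valid for positive integers $l_i$. They yield
\[
\sum_{i=0}^j(1+i)\frac{\rho^i}{i!^\theta}\sup\big|\del_t^i\big[F(t,y+\sigma(t))\big]\big|\le\sum_{k\ge0}C_1^{1+k}\big(2\rho+\|\sigma\|_j\big)^k .
\]
As $\|\sigma\|_j\le C\|\tau\|_j\le CN\eps$, the last sum is at most $2C_1$ for small $\rho$ and $\eps$. We apply this to $\eps^{-1}\chi_0(t)w^-(t,x_*+st+y)$ and to its first four $y$-derivatives. Together with the mean value formula, it gives
\begin{equation}\label{eq:Wminus}
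\|W^-\|_{\cA^3_j}\le C\eps,\qquad\|W^-[\tau_1]-W^-[\tau_2]\|_{\cA_j^3}\le C\eps\|\tau_1-\tau_2\|_j .
\end{equation}

\emph{Step 2: the nonlinear terms.} By \eqref{eq:Wplus}, the term $\int_{-\infty}^z\eps\del_t\alpha$ has Lipschitz constant $C\eta$. Let $\cM_0$ be the rest of $\cM$. We regard it as a function of the independent variables $\zeta=(\alpha,W^-,W^+,\tau)$, measured in $\cD_i^3$, $\cA_i^3$, $\cA_i^3$ and $\|\cdot\|_i$, where $i\le J$.

Expand $\cF[\phi+W]$ in powers of $(W,\del_zW,\tau)$. By Cauchy's estimates, a coefficient of degree $k$ is $O(C^{1+k})$. It tends to the corresponding coefficient of $\cF[u_\pm+W]$ at the rate $C^{1+k}e^{-2\nu|z|}$, together with three derivatives. Consequently, every term of $\cF[u^{\rm in}]-\cF^-$ for $z\le0$, and of $\cF[u^{\rm in}]-\cF^+$ for $z\ge1$, contains a factor $\alpha$, a factor $\del_z\alpha$, or an exponentially decaying coefficient. On $[0,1]$ all weights are comparable to $1$. Moreover, $\cF^I$ involves no derivative.

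It follows that $\cM_0$ is a power series in $\zeta$ which converges in $\cZ_i$ on a ball, with radius and bound independent of $i$ and $\eps$. Its constant term vanishes by \eqref{eq:profile}. With $i=J$ and \eqref{eq:Wminus}, this proves the bound on $\cR(0)$. With $i=j-3$, it shows that the terms of degree at least two contribute a Lipschitz constant $C_N\eps$.

\emph{Step 3: the linear terms.} Put $\cL_\pm=A(u_\pm)-s-B(u_\pm)\del_z$. The linear part of $\cM_0$ is
\begin{multline*}
\cM_1\zeta=\cL\big(\alpha+(1-\psi)W^-+\psi W^+\big)-\tau(\phi-u_-)\\
-(1-\psi)\cL_-W^--\psi\cL_+W^++\int_{-\infty}^z\psi'\,(\cL_+W^+-\cL_-W^-)\,dz' .
\end{multline*}
Since $g=w(\cdot,0)$ does not depend on $z$, we have $\cM_1(\alpha,0,g,\tau)=\mathbb L(\alpha,g,\tau)$. The contribution of $W^-$ has Lipschitz constant $C\eps$, by \eqref{eq:Wminus}. There remains the contribution of $W=W^+-g=\int_0^z\del_zW^+\,dz'$, namely
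\[
\cL(\psi W)-\psi\cL_+W+\int_{-\infty}^z\psi'\cL_+W\,dz' .
\]
Here $W$ and its derivatives appear only with coefficients which are $O(e^{-2\nu z})$. These absorb the factor $z$ produced by the integral defining $W$. The norm of this expression in $\cZ_{j-3}$ is thus at most $C\|\del_zW^+\|_{\cA^2_{j-3}}\le C\eta\|w\|_j$.
\end{proof}

\section{Matching of the outer and inner solutions}\label{sec:match}

Each of the above estimates gains a small factor and loses at most three derivatives. They can therefore be iterated about $J/6$ times.

\begin{proof}[Proof of Proposition~\ref{prop:cross}]
Given $\Xi=(w,\alpha,\tau)$, define $\mathcal T\Xi=(\hat w,\hat\alpha,\hat\tau)$ by
\[
(\hat\alpha,\hat g,\hat\tau)=\chi_0\,\mathbb S\,\cR(\Xi),\qquad
H\hat w=\hat\tau\mathsf e+\cN(w,\tau),\qquad\hat w(t,0)=\hat g(t).
\]
Lemmas~\ref{lem:transport}, \ref{lem:N}, \ref{lem:S} and \ref{lem:R} give $\|\mathcal T0\|_J\le C_0\eps$. Take $N=2C_0$. For small $\eps$ and $3\le j\le J$, the same lemmas give
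\[
\|\mathcal T\Xi-\mathcal T\Xi'\|_{j-3}\le\tfrac12\|\Xi-\Xi'\|_j\qquad\text{whenever }\|\Xi\|_j,\|\Xi'\|_j\le N\eps .
\]
The iterates $\Xi_k=\mathcal T^k0$ are smooth. By induction on $k\le J/6$,
\[
\|\Xi_{k+1}-\Xi_k\|_{J-3k}\le2^{-k}C_0\eps,\qquad\|\Xi_{k+1}\|_{J-3k}\le N\eps .
\]
We stop at $\Xi=\Xi_k$ with $k=\lfloor J/6\rfloor$. Then $\|\Xi\|_{\lfloor J/2\rfloor}\le N\eps$, and $\|\mathcal T\Xi-\Xi\|_{\lfloor J/2\rfloor}$ is negligible. For $t\in I$ we have
\[
Hw-\tau\mathsf e-\cN(w,\tau)=H(w-\hat w)-(\tau-\hat\tau)\mathsf e,\qquad
\cM=\mathbb L\big(\alpha-\hat\alpha,\,(w-\hat w)(\cdot,0),\,\tau-\hat\tau\big).
\]
The first identity and \eqref{eq:outer} show that \eqref{eq:outans} is an approximate solution for $0\le y\le L$. The second shows that $\del_z\cM$ and $\del_z^2\cM$ are negligible. By \eqref{eq:identity}, $u^{\rm in}$ is an approximate solution for $|y|\le2d$.

We use $u^{\rm in}$ for $|y|\le d$, the function $u_-+w^-$ for $y\le-2d$, and \eqref{eq:outans} for $y\ge2d$. For $d\le|y|\le2d$ the inner and outer functions differ by $\phi-u_\pm+\alpha$. This difference is $O(e^{-\nu d/(2\eps)})$, together with the derivatives in $(t,z)$ which enter $\cE$ and $\del_x\cE$. Joining the functions by a cutoff thus creates a negligible error. The bounds \eqref{eq:close}, and the bound on $\sigma$, follow from the bound on $\Xi$.

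Let $Y(t,\cdot)$ be the inverse of $X(t,\cdot)$. Then
\[
w^+(t,x)=\bar u(t,x-\sigma(t))-\bar u(t,x)+w\big(t,Y(t,x-\sigma(t))\big).
\]
The bound on $\Xi$ says that $w$ and $\sigma$ are tame. Hence $w^+$ is tame, by Fa\`a di Bruno's formula.

Finally, consider the shock $p+1$. There $\bar u=u_p$ and $\mathsf D=\mathsf e=0$. The matrix $\mathsf C=(A(u_p)-\bar s)^{-1}$ is constant, with eigenvalues at most $-c_1<0$. Also, $\cN(w,\tau)$ vanishes on every open set on which $w$ does. A characteristic of $H$ that starts in $\{t+c_1y>T+1\}$ stays in this set as $y$ decreases. It reaches $y=0$ at a point where $\chi_0=0$. By induction, the $w$-component of every iterate vanishes on this set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:app}]
Take $\tilde u=u_0$ to the left of the shock $0$, and apply Proposition~\ref{prop:cross} to this shock with $w^-=0$. For large $y_1$, the function $w^+$ is defined on the $4d$-neighborhood of the next shock, where $\bar u$ equals the left state of that shock. It can therefore serve as $w^-$ in the next step. After the shock $p+1$ we extend $\tilde u$ by $u_p$.
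\end{proof}

\section{Construction of the exact solutions}\label{sec:lin}

\subsection{The linearized system at a profile}

We replace $(t,x)$ by $(t/\eps,x/\eps)$, so that the viscosity becomes $1$. Multiplying the system by $(\del u/\del q)^{-1}$ puts it in the form $\cP(q)=0$, where
\[
\cP(q)=\big(\del_tv+M\del_x\omega,\ \ \del_t\omega-a(q)\del_x^2\omega+a_1(q)\del_xq+a_2(q)[\del_xq,\del_x\omega]\big)
\]
and $a_2(q)$ is bilinear. On a strip $S=(\text{time interval})\times\RR$ we use the norms
\begin{align*}
\|q\|_{\mathbb X_\gamma}&=\big\|e^{-\gamma t}(q,\del_tq,\del_xq,\del_t\del_xv,\del_x^2\omega)\big\|_{L^2(S)},&
\|h\|_{\mathbb Y_\gamma}&=\big\|e^{-\gamma t}(h,\del_xh^I)\big\|_{L^2(S)} .
\end{align*}
By a \emph{model} $\bar q$ we mean either a translate of one of the traveling waves of the fan, or one of its states, written in the variable $q$. A state is assigned the speed $s=0$.

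\begin{proposition}\label{prop:model}
There are $m\ge1$ and $\gamma_0,C>0$, depending only on the fan, with the following property. For every model $\bar q$ and $0<\gamma\le\gamma_0$, the operator $D\cP(\bar q):\mathbb X_\gamma\to\mathbb Y_\gamma$ on $S=\RR^2$ has a right inverse of norm at most $C\gamma^{-m}$.
\end{proposition}

This inverse need not be causal: unstable modes are integrated backward in time. Neutral modes, of any multiplicity, affect only the value of $m$.

Let $z=x-st$. Let $P_\lambda$ be the operator in $z$ obtained from $D\cP(\bar q)$ by replacing $\del_t$ with $\lambda-s\del_z$. In this subsection $\|\cdot\|$ is the norm of $L^2(\RR)$.

\begin{lemma}\label{lem:high}
Let $\re\lambda>0$ and $P_\lambda q=h$, with $v,h^I\in H^1$ and $\omega\in H^2$. Then, uniformly over the models,
\begin{equation}\label{eq:high}
|\lambda|\,\|q\|+\|v\|_{H^1}+\|(\lambda-s\del_z)v\|_{H^1}+\|\omega\|_{H^2}\le C\big(\|h^I\|_{H^1}+\|h^{II}\|+\|q\|\big).
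\end{equation}
\end{lemma}

\begin{proof}
The equations are
\[
(\lambda-s\del_z)v+M\omega'=h^I,\qquad(\lambda-s\del_z)\omega-a\omega''+a_3v'=h^{II}+O(|q|+|\omega'|),
\]
where $a_3(z)$ tends to the value of $E_\omega^{-1}G_v$ at the end states. The function $\zeta=v'+Ma^{-1}\omega$ satisfies
\[
(\lambda-s\del_z)\zeta+Ma^{-1}a_3\,\zeta=O\big(|\del_zh^I|+|h^{II}|+|q|+|\omega'|\big).
\]
The states of the fan are dissipative. Hence the symmetric part of $Ma^{-1}a_3$ is uniformly positive outside a compact set, and everywhere if the model is constant. If the model is a profile and $r>0$, then $s\ne0$. In all cases there is a weight $\varpi$, bounded above and below by positive constants, such that the symmetric part of $s\varpi'/(2\varpi)+Ma^{-1}a_3$ is uniformly positive. Taking the scalar product with $\varpi\zeta$, we find
\[
\|v'\|\le C\big(\|h^I\|_{H^1}+\|h^{II}\|+\|q\|+\|\omega'\|\big).
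\]
The spectrum of $a$ lies in a compact subset of the open right half-plane. Freezing coefficients gives the standard parabolic estimate
\[
|\lambda|\,\|\omega\|+\|\omega\|_{H^2}\le C\big(\|\lambda\omega-a\omega''\|+\|\omega\|\big).
\]
We combine the two estimates and absorb $\|\omega'\|$ by interpolation. The remaining terms of \eqref{eq:high} are read off from the first equation.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
We shall prove that, for $\re\lambda=\gamma\le\gamma_0$, the equation $P_\lambda q=h$ has a unique solution, and that
\begin{equation}\label{eq:res}
\|q\|\le C\gamma^{-m}\big(\|h^I\|_{H^1}+\|h^{II}\|\big).
\end{equation}
The proposition then follows from \eqref{eq:high} and Plancherel's theorem for the two-sided Laplace transform in $t$, at fixed $z$. We shall use the following consequence of \eqref{eq:diss}, valid at every state of the fan:
\begin{equation}\label{eq:det}
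|\det(\lambda-is\xi+i\xi A+\xi^2B)|\ge(\re\lambda)^n,\qquad\xi\in\RR,\quad\re\lambda>0.
\end{equation}

\emph{Step 1: constant models.} The estimate \eqref{eq:high} holds for each Fourier mode $\xi$. Its last term can be absorbed when $|\lambda|+|\xi|$ is large. For bounded $(\lambda,\xi)$ we use \eqref{eq:det} and Cramer's rule. This proves \eqref{eq:res} with $m=n$.

\emph{Step 2: profiles, large $|\lambda|$.} In the unknown $(v,\omega,\omega')\in\mathbb C^{2n-r}$, the equation is a first-order system, governed by an operator
\[
\mathbb T_\lambda=\del_z-\mathbb A(z,\lambda):H^1\to L^2 .
\]
The matrix $\mathbb A$ is affine in $\lambda$ and converges exponentially to limits $\mathbb A_\pm(\lambda)$. Up to a nonzero constant factor, $\det(i\xi-\mathbb A_\pm)$ is the determinant in \eqref{eq:det} at $u_\pm$. So $\mathbb A_\pm$ are hyperbolic for $\re\lambda>0$, and for bounded $\lambda$
\begin{equation}\label{eq:const}
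|(i\xi-\mathbb A_\pm(\lambda))^{-1}|\le C\gamma^{-n}(1+|\xi|)^{-1}.
\end{equation}
As $\lambda\to+\infty$, $r$ eigenvalues of $\mathbb A_\pm$ are asymptotic to $\lambda/s$. The others are asymptotic to the two square roots of $\lambda/a_i$, where $a_i$ runs over the eigenvalues of $a$. The unstable spaces of $\mathbb A_-$ and $\mathbb A_+$ therefore have the same dimension throughout $\re\lambda>0$. By Palmer's theorem \cite{Pal}, $\mathbb T_\lambda$ is Fredholm, with index equal to the difference of these dimensions, that is, zero.

By \eqref{eq:high}, $\mathbb T_\lambda$ is injective for $|\lambda|\ge R$, with $R$ large. It is then invertible, and \eqref{eq:res} holds for such $\lambda$. By the analytic Fredholm theorem, $\mathbb T_\lambda$ is invertible outside a discrete subset of $\{\re\lambda>0\}$.

\emph{Step 3: profiles, near the imaginary axis.} By compactness, it is enough to prove \eqref{eq:res} in a half-disc $\{|\lambda-\lambda_0|<r_0,\ \re\lambda>0\}$ around each point $\lambda_0\in i[-R,R]$.

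We use the conjugation lemma of M\'etivier and Zumbrun \cite{MZ}, which requires only that $\mathbb A$ be analytic in $\lambda$ and converge exponentially. It provides matrices $Z_\pm(z,\lambda)$, for $\pm z\ge0$ and $\lambda$ in a full disc around $\lambda_0$, such that $\del_zZ_\pm=\mathbb AZ_\pm-Z_\pm\mathbb A_\pm$. They are analytic in $\lambda$ and uniformly bounded, together with their inverses.

Let $\Pi_+$ be the stable projection of $\mathbb A_+$, and $\Pi_-$ the unstable projection of $\mathbb A_-$. In a small half-disc, each is a sum of fixed branches of eigenprojections of an analytic matrix. Such branches are meromorphic functions of $(\lambda-\lambda_0)^{1/l}$ near $0$, for some integer $l$ \cite[Chapter~II, \S1]{Kato}. The same is then true of the matrix
\[
\Phi(\lambda)(c_+,c_-)=Z_+(0,\lambda)\Pi_+c_+-Z_-(0,\lambda)\Pi_-c_- .
\]
The ranks of $\Pi_\pm$ add up to $2n-r$. Hence $\Phi(\lambda)$ is onto exactly when $\mathbb T_\lambda$ is injective. By Step~2, some maximal minor of $\Phi$ is not identically zero. This minor has at worst a zero of finite order at $\lambda_0$, and the entries of $\Phi$ have at worst poles. In a smaller half-disc, $\Phi$ therefore has a right inverse of norm at most $C|\lambda-\lambda_0|^{-m'}\le C\gamma^{-m'}$, for some $m'\ge0$. In particular, $\mathbb T_\lambda$ is invertible there.

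To estimate $\mathbb T_\lambda^{-1}F$, we first solve the equation on each half-line by means of $Z_\pm$ and \eqref{eq:const}. These solutions are $O(\gamma^{-n}\|F\|)$ in $L^2\cap L^\infty$. We remove their jump at $0$ by adding $Z_\pm e^{z\mathbb A_\pm}\Pi_\pm c_\pm$, with $|c_\pm|\le C\gamma^{-n-m'}\|F\|$. Up to sign, $e^{z\mathbb A_\pm}\Pi_\pm$ is the restriction to $\pm z>0$ of the inverse Fourier transform of $(i\xi-\mathbb A_\pm)^{-1}$. By \eqref{eq:const}, its $L^2$ norm is $O(\gamma^{-n})$. This proves \eqref{eq:res} with $m=2n+m'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $m$ be given by Proposition~\ref{prop:model}, and choose
\[
\kappa_0=1-\frac1{4m}<\kappa<1,\qquad\gamma=\eps^{1/(4m)} .
\]
Fix $\delta$ and $T$. Let $\tilde q$ be the approximate solution of Theorem~\ref{thm:app}, written in the variable $q$ on the rescaled strip $S=[0,T/\eps]\times\RR$. Its residual is supported in a set of area $O(\eps^{-2})$, so $\|\cP(\tilde q)\|_{\mathbb Y_0}$ is negligible.

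\emph{Step 1: a right inverse of $\tilde P=D\cP(\tilde q)$.} Take a partition $\sum_i\vartheta_i^2=1$ of $\RR^2$, formed by the lattice translates of one test function, and dilate it by the factor $\eps^{-1/2}$. For every $i$ there is a model $\bar q_i$ such that
\begin{equation}\label{eq:freeze}
|\del_x^l(\tilde q-\bar q_i)|\le C\eps^{1/2}\quad\text{on }S\cap\operatorname{supp}\vartheta_i,\qquad0\le l\le2 .
\end{equation}
This follows from \eqref{eq:close}. If the set comes within a distance $\eps^{-1/2}$ of a shock of the fan, we take a translate of its traveling wave. Indeed, the rescaled shift $\sigma_k(\eps t)/\eps$ varies by $O(\eps^{1/2})$ on the set. Otherwise we take the value of $u^\delta$ at a point of the set. In that case $u^\delta$ varies by $O(\eps^{1/2})$, and the tails of the profiles are exponentially small.

Let $Q_i$ be the right inverse of $P_i=D\cP(\bar q_i)$. For $h\in\mathbb Y_\gamma$, extended by zero outside $S$, put $Q'h=\sum_i\vartheta_iQ_i(\vartheta_ih)$ on $S$. The supports have bounded overlap, so $\|Q'\|\le C\gamma^{-m}$. Moreover,
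\[
\tilde PQ'h-h=\sum_i\Big([\tilde P,\vartheta_i]+\vartheta_i(\tilde P-P_i)\Big)Q_i(\vartheta_ih)\qquad\text{on }S .
\]
The operators in parentheses have norm $O(\eps^{1/2})$ from $\mathbb X_\gamma$ to $\mathbb Y_\gamma$. For the commutators, this comes from the derivatives of $\vartheta_i$. For the differences, it comes from \eqref{eq:freeze}, since the first $r$ components of $\tilde P$ and $P_i$ coincide. Using bounded overlap again, we get
\[
\|\tilde PQ'-\mathrm{Id}\|\le C\eps^{1/2}\gamma^{-m}=C\eps^{1/4}.
\]
Thus $Q=Q'(\tilde PQ')^{-1}$ is a right inverse of $\tilde P$. Removing the weight on $S$ gives
\begin{equation}\label{eq:Q}
\|Q\|_{\mathbb Y_0\to\mathbb X_0}\le C\gamma^{-m}e^{\gamma T/\eps}\le\exp(C\eps^{-\kappa_0}).
\end{equation}

\emph{Step 2: the nonlinear equation.} Write $\cP(\tilde q+q)=\cP(\tilde q)+\tilde Pq+\cP_2(q)$. Uniformly in $\eps$, the space $\mathbb X_0$ embeds in $C_tH^1_x$, and its norm controls $\del_x\omega$ in $L^2_tL^\infty_x$. The first $r$ components of $\cP_2$ vanish. The others are sums of products of the types
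\[
q\cdot q,\qquad q\cdot\del_xq,\qquad q\cdot\del_x^2\omega,\qquad\del_xq\cdot\del_x\omega,
\]
whose coefficients are bounded and smooth in $q$. On a fixed small ball we therefore have
\[
\|\cP_2(q_1)-\cP_2(q_2)\|_{\mathbb Y_0}\le C\big(\|q_1\|_{\mathbb X_0}+\|q_2\|_{\mathbb X_0}\big)\|q_1-q_2\|_{\mathbb X_0}.
\]
Since $\kappa>\kappa_0$, \eqref{eq:Q} shows that $(1+\|Q\|)^2\|\cP(\tilde q)\|_{\mathbb Y_0}$ is negligible. Hence $q\mapsto-Q(\cP(\tilde q)+\cP_2(q))$ is a contraction of the ball of radius $2\|Q\|\,\|\cP(\tilde q)\|_{\mathbb Y_0}$. Its fixed point satisfies $\cP(\tilde q+q)=0$.

In the original variables, we have obtained a strong solution $u^{\eps,\delta}$ on $[0,T]\times\RR$. The difference $u^{\eps,\delta}-\tilde u$ is negligible in $L^\infty_t(L^2_x\cap L^\infty_x)$. By Theorem~\ref{thm:app}, for $t\le T$,
\begin{equation}\label{eq:rate}
|u^{\eps,\delta}-u^\delta|\le C\eps+C\sum_{\text{shocks }k}e^{-|x-x_k-s_kt|/(C\eps)},\qquad
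\|(u^{\eps,\delta}-u^\delta)(t)\|_{L^2}\le C\eps^{1/2}.
\end{equation}

\emph{Step 3: the limit $\delta\to0$.} Fix a compact neighborhood in $\cU$ of the states and profiles of the fan. For each integer $l\ge2$, take $\delta=1/l$ and $T=l$. Choose $\eps_l\downarrow0$ so that, for $\eps\le\eps_l$, the solution $u^{\eps,\delta}$ exists, takes its values in this neighborhood, and lies within $1/l$ of $u^\delta$. The last requirement is imposed both in $L^\infty_tL^2_x$ and pointwise at a distance at least $1/l$ from the shocks, which is possible by \eqref{eq:rate}. For $\eps_{l+1}<\eps\le\eps_l$, set $u^\eps=u^{\eps,1/l}$ and $T_\eps=l$. The theorem follows from \eqref{eq:delta} and the uniform convergence stated after it.\qed

\section{Applications}\label{sec:appl}

\subsection{Gas dynamics with a general equation of state}

Let $v>0$, $\mathsf u$ and $\Theta>0$ denote the specific volume, the velocity and the temperature. The Navier--Stokes--Fourier equations are
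\begin{equation}\label{eq:NSF}
\begin{gathered}
\del_tv-\del_x\mathsf u=0,\qquad
\del_t\mathsf u+\del_xP=\eps\,\del_x\Big(\frac{\mu_1}v\del_x\mathsf u\Big),\\
\del_t\Big(e+\frac{\mathsf u^2}2\Big)+\del_x(P\mathsf u)=\eps\,\del_x\Big(\frac{\mu_1}v\mathsf u\,\del_x\mathsf u+\frac{\mu_2}v\del_x\Theta\Big).
\end{gathered}
\end{equation}
We assume that $P,e,\mu_1,\mu_2$ are analytic functions of $(v,\Theta)$, with
\[
e_v=\Theta P_\Theta-P,\qquad P_v<0,\qquad e_\Theta>0,\qquad\mu_1,\mu_2>0 .
\]
The characteristic speeds are $0$ and $\pm c_*$, where $c_*^2=-P_v+\Theta P_\Theta^2/e_\Theta$.

\begin{corollary}\label{cor:gas}
Consider a Riemann solution of the Euler equations made of finitely many simple waves and of shocks which satisfy the strict Lax inequalities and have viscous profiles. Then it is a limit of solutions of \eqref{eq:NSF}, in the sense of Theorem~\ref{thm:main}. For a polytropic ideal gas, this applies to every classical Riemann solution without vacuum, whatever the laws $\mu_1,\mu_2$.
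\end{corollary}

\begin{proof}
Assumption~\ref{as:sys} holds with $\omega=(\mathsf u,\Theta)$, $M=(-1,0)$ and $a=\operatorname{diag}(\mu_1/v,\mu_2/(ve_\Theta))$. We have $Mb^{-1}G_v=-vP_v/\mu_1>0$. Along each Fourier mode of the system linearized at a constant state, the quantity $-P_v|\hat v|^2+|\hat{\mathsf u}|^2+(e_\Theta/\Theta)|\hat\Theta|^2$ is nonincreasing. So every state is dissipative.

At a rest point, the linearized profile equation has the matrix
\[
\begin{pmatrix}v/\mu_1&0\\0&v\Theta/\mu_2\end{pmatrix}
\begin{pmatrix}-(s^2+P_v)/s&P_\Theta\\P_\Theta&-se_\Theta/\Theta\end{pmatrix}.
\]
The second factor is symmetric, with determinant $e_\Theta(s^2-c_*^2)/\Theta$. If $c_*(u_+)<s<c_*(u_-)$, then $u_-$ is a saddle and $u_+$ is a sink. If $-c_*(u_+)<s<-c_*(u_-)$, then $u_-$ is a source and $u_+$ is a saddle. In both cases $V=\RR^2$, and case (ii) of Theorem~\ref{thm:main} applies. For a polytropic gas, every Lax shock has a profile, for arbitrary positive transport coefficients, by Gilbarg's theorem \cite{Gil}.
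\end{proof}

\subsection{Solutions with infinitely many shocks}

The solutions of \cite{PSM} consist of undercompressive shocks whose speeds increase to a limit $s_\star$ and whose states accumulate at three points. One of these points is the value of the solution for $x/t>s_\star$. The total variation is infinite.

\begin{corollary}\label{cor:infinite}
Let $(u_k)_{k\ge0}$ be a bounded sequence of dissipative states, joined by shocks whose speeds increase to $s_\star<\infty$. Let $u_\star\in\cU$ be an accumulation point of the sequence. Let $U$ be the self-similar function defined by these shocks for $x/t<s_\star$ and equal to $u_\star$ for $x/t>s_\star$. Then there are strong solutions $u^\eps$ of \eqref{eq:visc} on $[0,T_\eps]\times\RR$, with $T_\eps\to\infty$, which converge to $U$ in $L^2_{\rm loc}(\RR)$, uniformly on bounded time intervals.
\end{corollary}

\begin{proof}
Let $u_{k_l}\to u_\star$, and let $U_l$ be the fan formed by the first $k_l$ shocks. Then $U_l\to U$ in the stated sense. Apply case (i) of Theorem~\ref{thm:main} to each $U_l$, and let $l$ tend to infinity slowly enough as $\eps\to0$.
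\end{proof}

Thus the question raised in \cite[Section~9]{PSM} has a positive answer, with data converging to the Riemann data, for each of the solutions constructed there whose states satisfy \eqref{eq:diss}. On a given compact set of strictly hyperbolic states, \eqref{eq:diss} holds as soon as $B$ is close to the identity. Indeed, $B$ then has a positive symmetric part in a normalized eigenbasis of $A$. The models of \cite{PSM} are obtained by perturbation from the identity viscosity.

\section{Concluding remarks}

Within the class considered here, the viscous profile criterion implies that the whole wave fan is a vanishing viscosity limit. Consequently, when a Riemann problem has several solutions covered by Theorem~\ref{thm:main}, being a viscous limit with converging data does not distinguish between them.

The theorem does not identify the limit of the viscous solutions issued from the exact Riemann data. It gives the rates \eqref{eq:rate} for the separated fan $u^\delta$, but no rate for the centered fan. Sonic shocks, whose end states are not hyperbolic rest points, are not covered. Finally, analyticity of $f$ and $B$ is used to make the error small enough to overcome \eqref{eq:Q}, and we do not know whether smoothness would suffice.

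\end{document}
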